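\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\saw}{\mathrm{SAW}}
\newcommand{\psaw}{\mathsf{W}}
\newcommand{\psap}{\mathsf{P}}
\newcommand{\closes}{\text{ closes}}
\newcommand{\con}{\mathsf{Con}}
\newcommand{\inv}{\mathsf{Inv}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}

\title[Self-avoiding polygons and walks]{On self-avoiding polygons and walks: \\ closing and delocalization via segment inversion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ga$ be a uniformly chosen self-avoiding walk of length $n$ from the origin in $\Z^d$. We prove that, for all $d \geq 2$, $n \geq 1$ and $x \in \Z^d$, the probability that $\Ga$ ends at $x$ is at most $3(2d-1)^2 (n+1)^{-1+1/d}$. The closing probability is thus $O(n^{-2/3})$ when $d=3$ and $O(n^{-3/4})$ when $d=4$, at every length and with no hypothesis. For $d=2$, Hammond had obtained the exponent $4/7$ on a set of lengths of positive upper density, and $2/3$ conditionally. Our planar exponent is only $1/2$, but it holds at every length and uniformly in the endpoint. The proof is an injection: the walk is slid into contact with a translate of itself, and the segment between the two points of contact is traversed backwards.
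\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The uniform law on lattice paths that never revisit a site is the standard model of a polymer chain with excluded volume. In dimensions two, three and four, little has been proved about where such a path ends. This article bounds the probability that it ends at any prescribed place. We refer to \cite{MS93,BDGS} for background.

\subsection{The model}

Fix $d \geq 2$. A {\em self-avoiding walk} of length $n$ is a sequence $\ga = (\ga_0,\ldots,\ga_n)$ of distinct points of $\Z^d$ in which consecutive points are nearest neighbours. Those with $\ga_0 = 0$ form the set $\saw_n$, and we put $c_n = \vert \saw_n \vert$. Let $\psaw_n$ be the uniform law on $\saw_n$, and $\Ga$ a sample from it.

An element of $\saw_n$, with $n \geq 3$, {\em closes} if its endpoint is a neighbour of the origin. This forces $n$ to be odd. The edges of such a walk, together with the edge that joins its two ends, form a {\em polygon} of length $n+1$. We write $p_m$ for the number of translation classes of polygons of length $m$, and $\psap_m$ for the uniform law on these classes.

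\subsection{A combinatorial view of the closing probability}

Each class of polygons of length $n+1$ arises from exactly $2(n+1)$ closing walks, so that
\begin{equation}\label{e.closepc}
\psaw_n \big( \Ga \closes \big) = \frac{2(n+1)\, p_{n+1}}{c_n} \, .
\end{equation}
Let $\mu = \lim_n c_n^{1/n}$ be the connective constant. As in \cite{HamJoin}, define $\theta_m$ and $\xi_n$ by
$$
p_m = m^{-\theta_m} \mu^m \qquad \text{and} \qquad c_n = n^{\xi_n} \mu^n \, .
$$
Submultiplicativity gives $c_n \geq \mu^n$, and so $\xi_n \geq 0$. By (\ref{e.closepc}), an upper bound on the closing probability amounts to a lower bound on $\theta_{n+1} + \xi_n$.

\subsection{Upper bounds on endpoint probabilities: a review}

Duminil-Copin, Glazman, Hammond and Manolescu \cite{DGHM} proved two results for every $d \geq 2$. The closing probability is at most $n^{-1/4 + o(1)}$; and the endpoint is delocalized, in the sense that
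\begin{equation}\label{e.deloc}
\sup_{x \in \Z^d} \psaw_n \big( \Ga_n = x \big) \to 0 \, .
\end{equation}
The second result comes with no rate. Hammond \cite{HamPattern} improved the first to $n^{-1/2 + o(1)}$ by means of the snake method.

A different line of argument joins polygons. Madras \cite{Madras95} slid one planar polygon against another to show that $p_m \leq C m^{-1/2} \mu^m$. Hammond \cite{HamPoly} improved the power to $-3/2 + o(1)$ on a set of even $m$ of full density. For $d \geq 3$, he obtained the power $-2 + 1/d + o(1)$ on such a set, but for a variant of the model. He then combined joining with the snake method to take the closing exponent past one-half.

\begin{theorem}[Hammond {\cite{HamJoin}}]\label{t.hammond}
Let $d = 2$.
\begin{enumerate}
\item For each $\varepsilon > 0$, the odd $n$ for which $\psaw_n ( \Ga \closes ) \leq n^{-4/7 + \varepsilon}$ have upper density at least $1/1250$ among the odd integers.
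\item If $\theta_m$ and $\xi_n$ converge in $[0,\infty]$, then their limits sum to at least $5/3$, and $\psaw_n ( \Ga \closes ) \leq n^{-2/3 + o(1)}$.
\end{enumerate}
\end{theorem}

This theorem is confined to the plane and to endpoints adjacent to the origin. It also requires either a choice of lengths or an unproved hypothesis.

When $d \geq 5$, the lace expansion \cite{HS92} gives stronger bounds than those proved below. Our results are therefore of interest when $d$ is two, three or four.

\subsection{The main result}

We bound the probability of every endpoint, at every length and in every dimension.

\begin{theorem}\label{t.main}
Let $d \geq 2$.
\begin{enumerate}
\item For every $n \geq 1$ and $x \in \Z^d$,
$$
\psaw_n \big( \Ga_n = x \big) \leq 3 (2d-1)^2 \, (n+1)^{-1 + 1/d} \, .
$$
\item For every odd $n \geq 3$,
$$
\psaw_n \big( \Ga \closes \big) \leq 6d (2d-1)^2 \, (n+1)^{-1 + 1/d}
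$$
and
$$
\theta_{n+1} + \xi_n \geq 2 - \frac{1}{d} - \frac{\log \big( 3d(2d-1)^2 \big)}{\log (n+1)} \, .
$$
\end{enumerate}
\end{theorem}

For $d \geq 3$, the conclusions of both parts of Theorem~\ref{t.hammond} thus hold unconditionally at all large odd lengths, and the two probability bounds hold uniformly in the endpoint. The exponent $1/2 - o(1)$ of \cite{HamPattern} becomes $2/3$ when $d=3$ and $3/4$ when $d = 4$. In every dimension, the first part gives a polynomial rate in (\ref{e.deloc}).

In the plane, the bound may be expressed through the size of the walk. Define the {\em extent} $\ext(\ga)$ of a planar walk or polygon $\ga$ to be the sum of the two side lengths of the smallest axis-parallel rectangle that contains it.

\begin{theorem}\label{t.plane}
Let $d = 2$.
\begin{enumerate}
\item For every $n \geq 1$ and $x \in \Z^2$,
$$
\psaw_n \big( \Ga_n = x \big) \leq \frac{9}{\max \big\{ 2\sqrt{n+1} - 2 \, , \, \Vert x \Vert_1 \big\}} \, .
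$$
\item For every odd $n \geq 3$, writing $R_{n+1}$ for the mean extent of a polygon under $\psap_{n+1}$,
$$
\psaw_n \big( \Ga \closes \big) \leq \frac{36}{R_{n+1}} \, .
$$
\end{enumerate}
\end{theorem}

Unconditionally, our planar exponent is $1/2$. We do not prove the $n^{-4/7}$ bound at every length when $d=2$, and Theorem~\ref{t.hammond}(1) remains stronger than our result on the set of lengths that it covers. Theorem~\ref{t.plane}(2) shows that the $n^{-4/7}$ bound can fail at an odd length $n$ only if $R_{n+1} < 36 n^{4/7}$. The predicted order of $R_{n+1}$ is $n^{3/4}$; see \cite{LSW}.

\subsection{Sliding and inversion in unison}

From \cite{Madras95} we take the idea of sliding two objects into contact and counting the positions at which they meet. Here the two objects are copies of a single walk. The contact is used to rearrange the steps of that walk, so that the output is hardly longer than the input. This is why no regularity of $c_n$ or $p_n$ in $n$ is needed.

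Transformations of a segment between two chosen sites are familiar from Monte Carlo algorithms, notably the one in \cite{MOS90}, where they are designed to fix the endpoints. Ours is designed to move the endpoint, by an amount from which the transformation can be undone.

\medskip

\noindent{\bf Structure of the paper.}
Section~\ref{s.notation} sets notation and Section~\ref{s.idea} describes the argument informally. Section~\ref{s.inversion} defines contacts and inversion and states their two key properties. These are proved in Sections~\ref{s.injective} and~\ref{s.many}. The theorems are derived in Section~\ref{s.proof}, and Section~\ref{s.further} indicates where the method stops.

\section{Some general notation and tools}\label{s.notation}

\subsection{Intervals, projections and differences}

For integers $a \leq b$, we write $[a,b]$ for $\{a,a+1,\ldots,b\}$. The standard basis vectors are $e_1,\ldots,e_d$. For $k \in [1,d]$, the map $\pi_k : \Z^d \to \Z^{d-1}$ deletes the $k$th coordinate.

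For $\ga \in \saw_n$, the {\em vertex set} and the {\em difference set} are
$$
V(\ga) = \big\{ \ga_t : t \in [0,n] \big\} \qquad \text{and} \qquad D(\ga) = \big\{ \ga_s - \ga_t : s,t \in [0,n] \big\} \, .
$$
We have $D(\ga) = -D(\ga)$ and, since $\ga_0 = 0$, also $V(\ga) \subseteq D(\ga)$. The sets $V(\ga)$ and $V(\ga) + u$ are disjoint exactly when $u \notin D(\ga)$.

\subsection{Two inequalities}

A self-avoiding walk of positive length has at most $2d-1$ self-avoiding extensions by one step. Hence
\begin{equation}\label{e.twosteps}
c_{n+2} \leq (2d-1)^2 \, c_n \qquad \text{for } n \geq 1 \, .
\end{equation}
Our only outside input is the Loomis--Whitney inequality \cite{LW49}: every finite $A \subset \Z^d$ satisfies
\begin{equation}\label{e.lw}
\vert A \vert^{d-1} \leq \prod_{k=1}^d \vert \pi_k A \vert \, .
\end{equation}

\section{An impression of the ideas for the main proof}\label{s.idea}

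Take a walk $\ga$ that ends at $x$. Bring a copy of $\ga$ in from afar along a coordinate direction, and stop one step before it would meet the original. The copy is then $\ga + u$ for some vector $u$, and a single edge connects a point $\ga_i$ of the original to a point $\ga_j + u$ of the copy. Suppose that $i < j$. A translate of this edge connects $\ga + u$ to a third copy, $\ga + 2u$.

These two edges create a new route. Follow the first copy up to time $i$ and cross to the second. Travel backwards along the second copy from time $j$ to time $i$, and cross to the third. Then follow the third copy from time $j$ to its end. Each step of $\ga$ has been used once, and two steps have been added. If the three copies are disjoint, the route is self-avoiding.

The route ends at $x + 2u$, so that $u$ can be read off when $x$ is known. Knowing $u$, we can locate the two added steps, because they are the only place at which the route contains a chord equal to $u$. No information is lost.

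The gain in the count is therefore the number of ways in which the copy may be brought in. This is governed by the size of the shadow that $\ga$ casts in the sliding direction, and some shadow has at least $n^{1 - 1/d}$ points.

One issue needs care. The first and third copies may meet even though consecutive copies do not. We avoid this by keeping only those transversal shifts whose doubles separate the shadows. A parity argument shows that at least one third of the shifts are kept.

\section{Contacts and inversion: two key properties}\label{s.inversion}

\begin{definition}\label{d.contact}
Let $\ga \in \saw_n$. Consider a triple $(i,j,e)$ with $0 \leq i < j \leq n$ and $e \in \{ \pm e_1, \ldots, \pm e_d \}$. Its {\em offset} is
$$
u = \ga_i - \ga_j + e \, .
$$
The triple is a {\em contact} of $\ga$ if $u \notin D(\ga)$ and $2u \notin D(\ga)$. The set of contacts of $\ga$ is denoted by $\con(\ga)$.
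\end{definition}

\begin{definition}\label{d.inversion}
Let $\ga \in \saw_n$, and let $(i,j,e) \in \con(\ga)$ have offset $u$. The {\em inversion} $\inv(\ga;i,j,e)$ is the sequence $\chi = (\chi_0,\ldots,\chi_{n+2})$ given by
\begin{equation}\label{e.inversion}
\chi_t =
\begin{cases}
\ga_t & \text{if } t \in [0,i] \, , \\
\ga_{i+j+1-t} + u & \text{if } t \in [i+1,j+1] \, , \\
\ga_{t-2} + 2u & \text{if } t \in [j+2,n+2] \, .
\end{cases}
\end{equation}
\end{definition}

For example, the closing walk $(0,0),(1,0),(1,1),(0,1)$ has the contact $(1,3,e_1)$, with offset $(2,-1)$. Its inversion at this contact is
$$
(0,0),\ (1,0),\ (2,0),\ (3,0),\ (3,-1),\ (4,-1) \, .
$$

The first key property is that inversion is injective once the endpoint is fixed.

\begin{proposition}\label{p.injective}
Let $n \geq 1$ and $x \in \Z^d$. The map $\inv$ is an injection from
$$
\big\{ (\ga;i,j,e) : \ga \in \saw_n \, , \ \ga_n = x \, , \ (i,j,e) \in \con(\ga) \big\}
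$$
into $\saw_{n+2}$.
\end{proposition}

The second is that every walk has many contacts.

\begin{proposition}\label{p.many}
Let $n \geq 1$ and $\ga \in \saw_n$.
\begin{enumerate}
\item For any $d \geq 2$, we have $\vert \con(\ga) \vert \geq \tfrac{1}{3} (n+1)^{1 - 1/d}$.
\item If $d = 2$, then $\vert \con(\ga) \vert \geq \ext(\ga)$.
\end{enumerate}
\end{proposition}

\section{Inversion is injective: the proof of Proposition~\ref{p.injective}}\label{s.injective}

In the next two lemmas, $(i,j,e)$ is a contact of $\ga \in \saw_n$ with offset $u$, and $\chi = \inv(\ga;i,j,e)$. We rewrite (\ref{e.inversion}) as
\begin{equation}\label{e.level}
\chi_t = \ga_{\sigma(t)} + \lambda(t) \, u \, .
\end{equation}
Here the {\em level} $\lambda(t)$ equals $0$, $1$ and $2$ on the three successive intervals in (\ref{e.inversion}); in particular, it is non-decreasing. The function $\sigma$ maps these intervals bijectively onto $[0,i]$, $[i,j]$ and $[j,n]$ respectively.

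\begin{lemma}\label{l.saw}
The sequence $\chi$ belongs to $\saw_{n+2}$ and ends at $\ga_n + 2u$.
\end{lemma}
\noindent{\bf Proof.}
By (\ref{e.inversion}), $\chi_0 = 0$ and $\chi_{n+2} = \ga_n + 2u$. Consecutive points of equal level are neighbours, because $\ga$ is a walk. At the two changes of level,
\begin{equation}\label{e.newsteps}
\chi_{i+1} - \chi_i = \ga_j + u - \ga_i = e \qquad \text{and} \qquad \chi_{j+2} - \chi_{j+1} = \ga_j + u - \ga_i = e \, .
\end{equation}
So $\chi$ is a nearest-neighbour path.

Suppose that $\chi_s = \chi_t$ with $s \leq t$. By (\ref{e.level}),
$$
\big( \lambda(t) - \lambda(s) \big) \, u = \ga_{\sigma(s)} - \ga_{\sigma(t)} \in D(\ga) \, .
$$
Neither $u$ nor $2u$ lies in $D(\ga)$, so $\lambda(s) = \lambda(t)$. Then $\sigma(s) = \sigma(t)$, since $\ga$ is self-avoiding. As $\sigma$ is injective on each level, $s = t$. \qed

\begin{lemma}\label{l.chord}
The pairs $(s,t)$ such that $0 \leq s < t \leq n+2$ and $\chi_t - \chi_s = u$ are exactly $(i,j+1)$ and $(i+1,j+2)$.
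\end{lemma}
\noindent{\bf Proof.}
Let $s < t$, and set $a = \lambda(t) - \lambda(s) \in \{0,1,2\}$. By (\ref{e.level}), the equation $\chi_t - \chi_s = u$ is equivalent to
$$
\ga_{\sigma(t)} - \ga_{\sigma(s)} = (1 - a) \, u \, .
$$
If $a$ is $0$ or $2$, this would place $u$ or $-u$ in the symmetric set $D(\ga)$, which is impossible. The equation therefore holds exactly when $a = 1$ and $\sigma(s) = \sigma(t)$.

If the two levels are $0$ and $1$, the common value of $\sigma$ lies in $[0,i] \cap [i,j] = \{i\}$, and $(s,t) = (i,j+1)$. If they are $1$ and $2$, it lies in $[i,j] \cap [j,n] = \{j\}$, and $(s,t) = (i+1,j+2)$. \qed

\medskip

\noindent{\bf Proof of Proposition~\ref{p.injective}.}
The image lies in $\saw_{n+2}$ by Lemma~\ref{l.saw}. We recover $(\ga;i,j,e)$ from $\chi$ and the fixed point $x$ in four steps.
\begin{itemize}
\item The offset is $u = \tfrac{1}{2} ( \chi_{n+2} - x )$, by Lemma~\ref{l.saw}.
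\item By Lemma~\ref{l.chord}, $(i,j+1)$ is the pair with the smaller first entry among the two pairs $s < t$ for which $\chi_t - \chi_s = u$. This determines $i$ and $j$.
\item By (\ref{e.newsteps}), $e = \chi_{i+1} - \chi_i$.
\item With $i$, $j$ and $u$ known, (\ref{e.inversion}) gives $\ga_t$ for every $t \in [0,n]$. \qed
\end{itemize}

\section{Contacts are plentiful: the proof of Proposition~\ref{p.many}}\label{s.many}

Fix $\ga \in \saw_n$ and write $D = D(\ga)$. For $k \in [1,d]$, set
$$
S_k = \pi_k D \qquad \text{and} \qquad T_k = \big\{ w \in S_k : 2w \notin S_k \big\} \, .
$$
The set $S_k$ consists of the transversal shifts at which a copy of $\ga$ sliding in direction $e_k$ meets the original. The shifts that we keep are those in $T_k$.

\begin{lemma}\label{l.slide}
We have $\vert \con(\ga) \vert \geq \sum_{k=1}^d \vert T_k \vert$.
\end{lemma}
\noindent{\bf Proof.}
Let $w \in T_k$. Since $0 \in S_k$, we have $w \neq 0$. Among the elements of $D$ that $\pi_k$ maps to $w$, let $v$ be the one with the greatest $k$th coordinate. Choose $a,b \in [0,n]$ with $v = \ga_a - \ga_b$; then $a \neq b$, because $w \neq 0$.

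By the choice of $v$, we have $v + e_k \notin D$. Also $2(v + e_k) \notin D$, because $\pi_k$ maps this vector to $2w \notin S_k$.

If $a < b$, then $(a,b,e_k)$ is a contact, with offset $v + e_k$. If $a > b$, then $(b,a,-e_k)$ has offset $-(v + e_k)$, and it is a contact because $D = -D$.

The contact $(i,j,e)$ so obtained determines the pair $(k,w)$. Indeed, $k$ is the index for which $e = \pm e_k$. The vector $w$ equals $\pi_k(\ga_i - \ga_j)$ if $e = e_k$, and $\pi_k(\ga_j - \ga_i)$ if $e = -e_k$. Distinct pairs thus give distinct contacts. \qed

\begin{lemma}\label{l.parity}
Let $m \geq 1$, and let $S \subset \Z^m$ be a finite set with at least two elements that is connected under nearest-neighbour adjacency. Then
$$
\big\vert \{ w \in S : 2w \notin S \} \big\vert \geq \tfrac{1}{3} \vert S \vert \, .
$$
\end{lemma}
\noindent{\bf Proof.}
Let $E$ be the set of points of $S$ all of whose coordinates are even. Doubling is an injection from $\{ w \in S : 2w \in S \}$ into $E$. The set in the statement therefore has at least $\vert S \setminus E \vert$ elements.

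Every point of $E$ has a neighbour in $S$. This neighbour has exactly one odd coordinate, so it lies in $S \setminus E$. A point with exactly one odd coordinate is adjacent to at most two points of $E$, namely those obtained by changing that coordinate by one. Hence $\vert E \vert \leq 2 \vert S \setminus E \vert$, which gives $\vert S \setminus E \vert \geq \vert S \vert/3$. \qed

\medskip

\noindent{\bf Proof of Proposition~\ref{p.many} (1).}
The set $V(\ga)$ has $n+1$ elements. By (\ref{e.lw}) and $V(\ga) \subseteq D$, there is $k \in [1,d]$ for which
$$
\vert S_k \vert \geq \vert \pi_k V(\ga) \vert \geq (n+1)^{1 - 1/d} > 1 \, .
$$
The set $\pi_k V(\ga)$ is connected, since consecutive points of $\ga$ project to equal or neighbouring points. The set $S_k$ is the union over $t \in [0,n]$ of the translates $\pi_k V(\ga) - \pi_k \ga_t$. Each of these contains the origin, so $S_k$ is connected as well. Lemmas~\ref{l.slide} and~\ref{l.parity} now yield
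$$
\vert \con(\ga) \vert \geq \vert T_k \vert \geq \tfrac{1}{3} \vert S_k \vert \geq \tfrac{1}{3} (n+1)^{1 - 1/d} \, .
$$

\noindent{\bf (2).}
When $d = 2$, the set $\pi_k V(\ga)$ is an interval of $h_k + 1$ integers, where $h_1 + h_2 = \ext(\ga)$. Thus $S_k = [-h_k,h_k]$, and $T_k$ consists of the integers $w$ with $h_k/2 < \vert w \vert \leq h_k$. There are $2 \lceil h_k/2 \rceil \geq h_k$ of these, and Lemma~\ref{l.slide} completes the proof. \qed

\section{Proving Theorems~\ref{t.main} and~\ref{t.plane}}\label{s.proof}

By Proposition~\ref{p.injective} and (\ref{e.twosteps}), for all $n \geq 1$ and $x \in \Z^d$,
\begin{equation}\label{e.key}
\sum_{\ga \in \saw_n : \, \ga_n = x} \vert \con(\ga) \vert \, \leq \, c_{n+2} \, \leq \, (2d-1)^2 \, c_n \, .
\end{equation}

\noindent{\bf Proof of Theorem~\ref{t.main} (1).}
By Proposition~\ref{p.many}(1), the left-hand side of (\ref{e.key}) is at least
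$$
\tfrac{1}{3} (n+1)^{1 - 1/d} \cdot c_n \, \psaw_n \big( \Ga_n = x \big) \, .
$$
Rearranging gives the result.

\noindent{\bf (2).}
The first bound follows by summing part (1) over the $2d$ neighbours of the origin. For the second, we use (\ref{e.closepc}), $\mu \geq 1$ and $\xi_n \geq 0$ to find that
$$
\psaw_n \big( \Ga \closes \big) = 2 \mu \, (n+1)^{1 - \theta_{n+1}} \, n^{-\xi_n} \geq 2 \, (n+1)^{1 - \theta_{n+1} - \xi_n} \, .
$$
Comparing this with the first bound and taking logarithms yields the stated inequality. \qed

\medskip

\noindent{\bf Proof of Theorem~\ref{t.plane} (1).}
By Proposition~\ref{p.many}(2) and (\ref{e.key}),
\begin{equation}\label{e.keyplane}
\sum_{\ga \in \saw_n : \, \ga_n = x} \ext(\ga) \leq 9 c_n \, .
\end{equation}
Let $\ga$ be a walk in this sum, and let its bounding rectangle have side lengths $h_1$ and $h_2$. The rectangle contains $0$ and $x$, so $\ext(\ga) \geq \Vert x \Vert_1$. It contains at least $n+1$ lattice points, so
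$$
\ext(\ga) + 2 = (h_1 + 1) + (h_2 + 1) \geq 2 \sqrt{(h_1+1)(h_2+1)} \geq 2 \sqrt{n+1} \, .
$$
Substituting these two bounds into (\ref{e.keyplane}) gives the result.

\noindent{\bf (2).}
Summing (\ref{e.keyplane}) over the four neighbours of the origin, we see that the extents of the closing walks of length $n$ add up to at most $36 c_n$. A closing walk has the same extent as its polygon, and every polygon class comes from the same number of closing walks. The mean extent of these walks is therefore $R_{n+1}$. Their number is $c_n \, \psaw_n ( \Ga \closes )$, whence $R_{n+1} \, \psaw_n ( \Ga \closes ) \leq 36$. \qed

\section{Towards the exponent one}\label{s.further}

The natural next target is
\begin{equation}\label{e.target}
\sup_{x \in \Z^d} \psaw_n \big( \Ga_n = x \big) \leq n^{-1 + o(1)} \qquad \text{for all } d \geq 2 \text{, along all } n \, .
\end{equation}
In the plane, this would give both conclusions of Theorem~\ref{t.hammond} unconditionally at every large odd length. We have not proved (\ref{e.target}) for $d$ equal to two, three or four. Two features of the argument stand in the way.

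First, the offset of a contact lies on the outer vertex boundary of $D(\ga)$. For a walk that fills a cube, this boundary has $O(n^{1 - 1/d})$ points. The exponent in Proposition~\ref{p.many}(1) therefore cannot be raised by counting distinct offsets for an arbitrary walk. One would need to show that walks ending at $x$ are typically far from compact.

Second, one might invert twice, so that a copy slid in one direction and then in another reaches a full-dimensional set of endpoints. But the endpoint then reveals only the sum of the two offsets, and the first step in the proof of Proposition~\ref{p.injective} fails. A good bound on the number of pairs of inversions that produce a given walk from the endpoint $x$ would improve Theorem~\ref{t.main}.

\end{document}
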